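\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbV}{\mathbb V}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bcf}{\beta_c^{\rm f}}
\newcommand{\lr}{\leftrightarrow}

\title{Power-law sharpness for the Potts model on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duminil-Copin, Raoufi and Tassion proved that connection probabilities in the random-cluster model decay exponentially for $\beta<\beta_c$. Their proof does not say how the rate depends on $\beta_c-\beta$. We bound the rate from below by a power of $\beta_c-\beta$, using an inequality between the spatial gradient of the Potts two-point function and its derivative in $\beta$. The results are the following.
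\begin{itemize}
\item For every integer $q\ge2$, on $\bbZ^d$ with $d\ge3$ and on all transitive graphs of polynomial growth of degree at least $3$, the wired one-arm probability at distance $n$ is at most $\exp[-c(\beta_c-\beta)^{37}n]$.
\item For every integer $q\ge2$, on all transient unimodular transitive graphs, the susceptibility is at most $C(\beta_c-\beta)^{-33}$. For even $q$, a power-law bound holds on every transitive graph with $\beta_c<\infty$.
\item For every real $q\ge1$, the susceptibility obeys a power-law bound on unimodular transitive graphs of exponential growth.
\end{itemize}
The proofs make no assumption on the order of the phase transition.
\end{abstract}

\section{Introduction}

\subsection{A gradient inequality for the two-point function}

The decision-tree method of \cite{DRT} shows that the phase transition is fast when large clusters are rare. It gives little when large clusters occupy a sizeable fraction of space, and this is why it produces no explicit rate. Our first result is a correlation inequality which is efficient precisely in that situation.

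Let $G=(V,E)$ be a finite graph with couplings $\lambda_e\ge0$, and let $q\ge1$. The random-cluster measure $\phi$ gives $\omega\in\{0,1\}^E$ a probability proportional to
\[
q^{k(\omega)}\prod_{e\in E}(e^{\lambda_e}-1)^{\omega_e},
\]
where $k(\omega)$ is the number of clusters. Write $\tau(x,y):=\phi[x\lr y]$.

\begin{theorem}\label{thm:gradient}
Let $q\ge2$ be an integer. For $a,b\in V$ and $xy\in E$, set
\[
W:=\tau(a,x)\tau(b,y)-\tau(a,y)\tau(b,x).
\]
Then
\begin{equation}\label{eq:quadratic}
W^2\le 2q\,\big(\tau(b,x)+\tau(b,y)\big)\,\frac{\partial\tau(a,b)}{\partial\lambda_{xy}}.
\end{equation}
If $q$ is even, then moreover
\begin{equation}\label{eq:linear}
|W|\le q\,\frac{\partial\tau(a,b)}{\partial\lambda_{xy}}.
\end{equation}
\end{theorem}

The proof uses Ginibre's duplicated variables \cite{Gin}. Inequality \eqref{eq:linear} is a version of an inequality of Lebowitz \cite{Leb} for the Ising model, which was used in \cite{BLP} to bound the surface tension from below. Its proof needs a real character of $\bbZ/q\bbZ$. The weaker inequality \eqref{eq:quadratic} does not: it follows from the Cauchy--Schwarz inequality for Ginibre's kernel, in the spirit of the argument of Regev and Stephens-Davidowitz \cite{RSD} for Gaussian sums on lattices.

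\subsection{Quantitative sharpness of the phase transition}

We follow the notation of \cite{DRT}. A \emph{weighted lattice} $(\bbG,J)$ is an infinite, locally finite graph $\bbG=(\bbV,\bbE)$, with couplings $(J_e)_{e\in\bbE}$ invariant under a group of automorphisms acting transitively on $\bbV$. We discard edges of zero coupling and assume that $\bbG$ is connected. We fix an origin $0$ and write $\Lambda_n$ for the ball of radius $n$ around it. For $U\subset\bbV$, the boundary $\partial U$ is the set of vertices of $U$ with a neighbour outside $U$.

The lattice is \emph{unimodular} if the group can be chosen to satisfy the mass-transport principle. This is the case for Cayley graphs with translation-invariant couplings, and for all amenable lattices \cite[Chapter 8]{LP}.

For finite $U$, let $\phi^{\rm f}_{U,\beta,q}$ be the random-cluster measure with $\lambda_e=\beta J_e$ on the graph induced by $U$. Let $\phi^{\rm w}_{U,\beta,q}$ be the measure obtained by counting clusters after identifying the vertices of $\partial U$. For $q\ge1$, these measures have infinite-volume limits $\phi^{\rm f}_{\bbG,\beta,q}$ and $\phi^{\rm w}_{\bbG,\beta,q}$, whose percolation thresholds we denote by $\bcf$ and $\beta_c$ respectively. One has $\beta_c\le\bcf$, and the two limits coincide for $\beta<\beta_c$. We refer to \cite{Gri} for background.

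We assume throughout that $\beta_c<\infty$, which is equivalent to $\bcf<\infty$. The constants $c,C\in(0,\infty)$ depend only on $(\bbG,J)$ and $q$, and may change from line to line.

\paragraph{The rate of exponential decay.}
Theorem~1.2 of \cite{DRT} states that for $q\ge1$ and $\beta<\beta_c$, there is $c_\beta>0$ with
\[
\phi^{\rm w}_{\Lambda_n,\beta,q}[0\lr\partial\Lambda_n]\le\exp[-c_\beta n].
\]
Our main theorem gives an explicit value of $c_\beta$. We say that $\bbG$ has polynomial growth of degree $D$ if $cn^D\le|\Lambda_n|\le Cn^D$ for all $n\ge1$.

\begin{theorem}\label{thm:main}
Fix an integer $q\ge2$ and a weighted lattice of polynomial growth of degree $D\ge3$. There exists $c>0$ such that for every $\beta<\beta_c$ and $n\ge0$,
\[
\phi^{\rm w}_{\Lambda_n,\beta,q}[0\lr\partial\Lambda_n]\le\exp\big[-c\,(\beta_c-\beta)^{37}\,n\big].
\]
If $q$ is even, then $D\ge2$ suffices, and $37$ can be replaced by $19$.
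\end{theorem}

The theorem applies in particular to finite-range models on $\bbZ^d$, $d\ge3$, with no symmetry beyond translation invariance. It will be deduced from a bound on the infinite-volume measure, valid on many more graphs. Let $\cC_x$ be the cluster of $x$, and set
\[
\chi(\beta):=\phi^{\rm f}_{\bbG,\beta,q}\big[|\cC_0|\big].
\]

\begin{theorem}\label{thm:chi}
Consider a weighted lattice, and assume that one of the following holds.
\begin{itemize}
\item[{\rm(a)}] $q\ge2$ is an integer, and the lattice is transient and unimodular. Set $\gamma=33$.
\item[{\rm(b)}] $q\ge2$ is an even integer. Set $\gamma=15$ if $\bbG$ is amenable, and $\gamma=1$ otherwise.
\item[{\rm(c)}] $q\ge1$ is real, and the lattice is unimodular and has exponential growth. In this case $\gamma<\infty$ is a constant depending on $(\bbG,J)$ and $q$.
\end{itemize}
Then there exist $c,C>0$ such that for every $\beta<\bcf$ and $n\ge0$,
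\[
\chi(\beta)\le C(\bcf-\beta)^{-\gamma}
\qquad\text{and}\qquad
\phi^{\rm f}_{\bbG,\beta,q}\big[|\cC_0|>n\big]\le\exp\big[-c\,(\bcf-\beta)^{\gamma+1}n\big].
\]
\end{theorem}

The same bounds follow for $\phi^{\rm w}_{\bbG,\beta,q}$, with $\beta_c$ in place of $\bcf$. The value $\gamma=1$ in (b) is optimal, since the free measure on a regular tree is a Bernoulli percolation. The other exponents are surely far from optimal.

Let us compare these statements with earlier work. Hutchcroft \cite{Hut} extended the theorem of \cite{DRT} to the volume of clusters. He also showed that power-law bounds below $\beta_c$ follow from power-law decay \emph{at} $\beta_c$.

For Bernoulli percolation on $\bbZ^d$, Duminil-Copin, Kozma and Tassion \cite{DKT} bounded the correlation length by $\exp[C(\beta_c-\beta)^{-2}]$. Feng \cite{Feng} recently proved polynomial decay at criticality, which yields a power law for $c_\beta$ when $q=1$. On unimodular graphs of exponential growth, the case $q=1$ is due to Hutchcroft \cite{HutLoc,Hut}, and our proof of (c) adapts his argument.

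For $1<q<2$, Wu and Yang \cite{WY} proved continuity of the transition on $\bbZ^d$ and obtained logarithmic decay at criticality. For $q=2$, power-law bounds on $\chi$ are classical for the nearest-neighbour model on $\bbZ^d$ \cite{AG}, and are known on nonamenable unimodular graphs \cite{HutIsing}.

For $q\ge3$ and $d\ge3$, the transition is expected to be discontinuous, as is known for large $q$ \cite{LMMRS}. The wired measure then percolates at $\beta_c$, so one cannot proceed through decay at criticality. To our knowledge, no explicit lower bound on $c_\beta$ near $\beta_c$ was available in this range outside the perturbative regime.

\paragraph{Application to the ferromagnetic Potts model.}
Let $\mathbb P^\nu_{\Lambda_n,\beta,q}$ be the $q$-state Potts measure on $\Lambda_n$ with all spins outside $\Lambda_n$ equal to $\nu$. By the Edwards--Sokal coupling and the comparison between boundary conditions, $\mathbb P^\nu_{\Lambda_n,\beta,q}[\sigma_0=\nu]-\frac1q$ lies between $0$ and $\phi^{\rm w}_{\Lambda_n,\beta,q}[0\lr\partial\Lambda_n]$. Theorem~\ref{thm:main} therefore has the following consequence.

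\begin{theorem}
For the Potts model with $q\ge2$ states on $\bbZ^d$, $d\ge3$, there exists $c>0$ such that for every $\beta<\beta_c$ and $n\ge0$,
\[
0\le\mathbb P^\nu_{\Lambda_n,\beta,q}[\sigma_0=\nu]-\tfrac1q\le\exp\big[-c\,(\beta_c-\beta)^{37}n\big].
\]
\end{theorem}

\paragraph{What is not proved.}
One would like a power-law bound on $\chi$ for every real $q\ge1$ and every weighted lattice with $\beta_c<\infty$. We do not reach this. For non-integer $q$, Theorem~\ref{thm:chi} covers only unimodular graphs of exponential growth. For odd $q$, it leaves out graphs of quadratic growth and nonunimodular graphs. (For the square lattice, see Remark~\ref{rem:plane}.)

The integrality of $q$ enters only through Theorem~\ref{thm:gradient}. A proof of \eqref{eq:quadratic} for a real $q\ge1$, with any constant in place of $2q$, would extend Theorem~\ref{thm:main} and Theorem~\ref{thm:chi}(a) to that $q$.

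\paragraph{Organization.}
Section~\ref{sec:gradient} contains the proof of Theorem~\ref{thm:gradient}. Section~\ref{sec:chi} combines it with decision-tree estimates to prove Theorem~\ref{thm:chi}. Section~\ref{sec:main} passes to wired boundary conditions and proves Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:gradient}}\label{sec:gradient}

We view Potts spins as angles. Let $\Gamma:=(\frac{2\pi}q\bbZ/2\pi\bbZ)^V$, and let $\langle\cdot\rangle$ be the Potts measure on $\Gamma$, with weights $\exp[\sum_{uv\in E}\lambda_{uv}\one_{\sigma_u=\sigma_v}]$. We use the identity
\begin{equation}\label{eq:fourier}
\one_{\sigma_u=\sigma_v}=\frac1q\sum_{k=0}^{q-1}\cos k(\sigma_u-\sigma_v).
\end{equation}
For $m\in\bbZ^V$, set $g(m):=\langle e^{im\cdot\sigma}\rangle$. The Edwards--Sokal coupling gives
\begin{equation}\label{eq:ES}
g(m)=\phi\Big[\sum_{v\in\cC}m_v\equiv0\ (\mathrm{mod}\ q)\text{ for every cluster }\cC\Big].
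\end{equation}
In particular $g(m)=g(-m)=\langle\cos m\cdot\sigma\rangle$, and $\langle\cos k(\sigma_u-\sigma_v)\rangle=\tau(u,v)$ for $1\le k\le q-1$.

The first step is to write two independent samples in terms of their half-sum and half-difference, as in \cite{Gin}. Let $\widetilde\Gamma:=(\frac\pi q\bbZ/2\pi\bbZ)^V$. The \emph{parity} of $\alpha\in\widetilde\Gamma$ is $\varrho(\alpha):=(e^{iq\alpha_v})_{v\in V}\in\{\pm1\}^V$. Let $\mathbf E$ be the expectation for the law of a pair $(\alpha,\alpha')\in\widetilde\Gamma^2$ with weights
\begin{equation}\label{eq:kernel}
\one_{\varrho(\alpha)=\varrho(\alpha')}\,
\exp\Big[\frac2q\sum_{uv\in E}\lambda_{uv}\sum_{k=0}^{q-1}\cos k(\alpha_u-\alpha_v)\cos k(\alpha'_u-\alpha'_v)\Big].
\end{equation}

\begin{lemma}\label{lem:gram}
Under $\mathbf E$, the configurations $\sigma:=\alpha+\alpha'$ and $\sigma':=\alpha-\alpha'$ are independent, with law $\langle\cdot\rangle$. Moreover,
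\[
(F,F'):=\mathbf E\big[F(\alpha)\overline{F'(\alpha')}\big]
\]
is a positive semidefinite Hermitian form on functions from $\widetilde\Gamma$ to $\mathbb C$.
\end{lemma}

\begin{proof}
The map $(\alpha,\alpha')\mapsto(\alpha+\alpha',\alpha-\alpha')$ is a homomorphism from the group of pairs of equal parity onto $\Gamma^2$. All its fibres therefore have the same size. By \eqref{eq:fourier} and the identity $\cos(s+t)+\cos(s-t)=2\cos s\cos t$, the exponential in \eqref{eq:kernel} is the product of the Potts weights of $\sigma$ and $\sigma'$. This proves the first claim.

For the second, expand the exponential in power series and sum over the common parity. This writes \eqref{eq:kernel} as a sum of terms $h(\alpha)h(\alpha')$ with $h$ real.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gradient}]
Write $\|F\|^2:=(F,F)$ and $Y_m(\alpha):=e^{im\cdot\alpha}$. For $m,m'\in\bbZ^V$, Lemma~\ref{lem:gram} gives
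\begin{equation}\label{eq:gram}
(Y_{m+m'},Y_{m-m'})=\mathbf E\big[e^{im\cdot\sigma'}e^{im'\cdot\sigma}\big]=g(m)g(m').
\end{equation}
In particular $\|Y_m\|^2=g(m)$, and
\begin{equation}\label{eq:cov}
\begin{aligned}
\|Y_{m+m'}-Y_{m-m'}\|^2&=g(m+m')+g(m-m')-2g(m)g(m')\\
&=2\Cov(\cos m\cdot\sigma,\cos m'\cdot\sigma).
\end{aligned}
\end{equation}
All such covariances are thus nonnegative. Together with \eqref{eq:fourier}, this implies that for $1\le k\le q-1$,
\begin{equation}\label{eq:derivative}
\begin{aligned}
\frac{\partial\tau(a,b)}{\partial\lambda_{xy}}&=\Cov\big(\cos k(\sigma_a-\sigma_b),\one_{\sigma_x=\sigma_y}\big)\\
&\ge\frac1q\Cov\big(\cos k(\sigma_a-\sigma_b),\cos k(\sigma_x-\sigma_y)\big).
\end{aligned}
\end{equation}

\smallskip\noindent\textbf{Assume $q\ge3$.}
Let $\mathbf e_v$ be the coordinate vectors of $\bbZ^V$, and set
\[
m_\pm:=(\mathbf e_a-\mathbf e_b)\pm(\mathbf e_x-\mathbf e_y),
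\qquad
m_0:=\mathbf e_a+\mathbf e_b-\mathbf e_x-\mathbf e_y.
\]
By \eqref{eq:gram},
\[
(Y_{m_-},Y_{m_0})=\tau(a,x)\tau(b,y)
\qquad\text{and}\qquad
(Y_{m_+},Y_{m_0})=\tau(a,y)\tau(b,x).
\]
Hence $W=(Y_{m_-}-Y_{m_+},Y_{m_0})$. The Cauchy--Schwarz inequality, \eqref{eq:cov} and \eqref{eq:derivative} with $k=1$ give
\[
W^2\le\|Y_{m_+}-Y_{m_-}\|^2\,\|Y_{m_0}\|^2\le2q\,\frac{\partial\tau(a,b)}{\partial\lambda_{xy}}\,g(m_0).
\]
If $\cC_b$ contains neither $x$ nor $y$, then the sum of $m_0$ over $\cC_b$ is $1$ or $2$, which is nonzero modulo $q$. So \eqref{eq:ES} yields $g(m_0)\le\tau(b,x)+\tau(b,y)$, and \eqref{eq:quadratic} follows.

\smallskip\noindent\textbf{Assume $q$ is even.}
Set $S_{uv}:=\cos\frac q2(\sigma_u-\sigma_v)\in\{\pm1\}$, and define $S'_{uv}$ in the same way from $\sigma'$. Then $S_{uv}S_{vw}=S_{uw}$ and $S_{ax}S'_{ax}=\varrho_a(\alpha)\varrho_x(\alpha)$. Consider
\[
F_\pm(\alpha):=\sin\tfrac q2(\alpha_a-\alpha_b)\,\sin\tfrac q2(\alpha_x-\alpha_y)\,\one_{\varrho_a(\alpha)\varrho_x(\alpha)=\pm1}.
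\]
Since $\cos(s+t)-\cos(s-t)=-2\sin s\sin t$, we have
\begin{align*}
0\le8\|F_\pm\|^2&=\mathbf E\big[(S_{ab}-S'_{ab})(S_{xy}-S'_{xy})(1\pm S_{ax}S'_{ax})\big]\\
&=2\Cov(S_{ab},S_{xy})\pm2\big(\langle S_{by}\rangle\langle S_{ax}\rangle-\langle S_{bx}\rangle\langle S_{ay}\rangle\big).
\end{align*}
Thus $|W|\le\Cov(S_{ab},S_{xy})$, and \eqref{eq:linear} follows from \eqref{eq:derivative} with $k=q/2$.

Finally, $|W|\le\tau(b,x)+\tau(b,y)$. So \eqref{eq:linear} implies \eqref{eq:quadratic}, which settles the remaining case $q=2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:chi}}\label{sec:chi}

In this section, we write $\phi_\beta:=\phi^{\rm f}_{\bbG,\beta,q}$ and $\tau_\beta(x,y):=\phi_\beta[x\lr y]$. We let $\Delta$ be the degree of $\bbG$, and set $L:=\max_e(e^{\bcf J_e}-1)/J_e$.

We use three results of Hutchcroft \cite[Theorem 1.5, Propositions 2.1 and 1.4]{Hut}, valid for every real $q\ge1$. Here $D^+$ is the lower right Dini derivative, and $0<\beta<\bcf$.
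\begin{itemize}
\item[(H1)] $\chi(\beta)<\infty$.
\item[(H2)] For every bounded increasing $F$, one has $D^+\phi_\beta[F]\ge L^{-1}\sum_e\Cov_\beta(F,\omega_e)$.
\item[(H3)] For every $n\ge1$,
\[
D^+\log\phi_\beta[|\cC_0|\ge n]\ge\frac1{2L}\Big(\frac{(1-e^{-1})\,n}{\phi_\beta[|\cC_0|\wedge n]}-1\Big).
\]
\end{itemize}
The last one comes from the OSSS inequality for monotonic measures of \cite{DRT}. Recall that the increment of a nondecreasing function is at least the integral of its derivative, so that these inequalities can be integrated.

The plan is to show that $\chi$ doubles when $\beta$ increases by a negative power of $\chi$. A first small increase of $\beta$ makes large clusters reasonably dense (Lemma~\ref{lem:finite}). A second one makes $\tau_\beta(0,\cdot)$ reasonably large at many vertices (Lemma~\ref{lem:two}). This forces $\tau_\beta(0,\cdot)$ to have a large gradient, so that $\chi$ grows quickly (Lemma~\ref{lem:ode}).

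\medskip
The first lemma is a quantitative counterpart of \cite[Lemma 3.1]{DRT}, proved by an iteration of the kind used by Menshikov \cite{Men}.

\begin{lemma}\label{lem:finite}
Let $f_n:[0,\beta_0)\to[0,1]$, $n\ge0$, be nondecreasing functions with $1=f_0\ge f_1\ge\cdots$. Set $\Sigma_n:=\sum_{k=0}^nf_k$. Assume that for some $\kappa>0$,
\begin{equation}\label{eq:hyp}
f_n(\beta)\le f_n(\beta')\exp\Big[-\frac{\kappa(\beta'-\beta)n}{\Sigma_n(\beta')}\Big]
\quad\text{whenever }\beta<\beta'\text{ and }\Sigma_n(\beta')\le\frac n4.
\end{equation}
Set $A:=11/\kappa$. Then, for $0<\delta\le\frac1{12}$, $n\ge1$ and $\beta\in[A\delta,\beta_0)$,
\[
\Sigma_n(\beta)\le\delta n\quad\Longrightarrow\quad\Sigma_\infty(\beta-A\delta)\le3\delta n.
\]
\end{lemma}

\begin{proof}
Set
\[
S:=\delta n,\qquad n_j:=2^jn,\qquad s_j:=\frac{3\delta}\kappa\,2^{-j}\log(3\cdot2^j),\qquad t_j:=\beta-\sum_{i<j}s_i.
\]
Note that $\sum_js_j=6\delta\kappa^{-1}\log6\le A\delta$. We show by induction that
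\[
\Sigma_{n_j}(t_j)\le(3-2^{1-j})S.
\]
For $j=0$, this is the assumption. If it holds for $j$, then $n_jf_{n_j}(t_j)\le\Sigma_{n_j}(t_j)\le3S\le n_j/4$. So \eqref{eq:hyp} gives
\[
n_jf_{n_j}(t_{j+1})\le3S\exp\Big[-\frac{\kappa s_jn_j}{3S}\Big]=2^{-j}S.
\]
Therefore
\[
\Sigma_{n_{j+1}}(t_{j+1})\le\Sigma_{n_j}(t_j)+n_jf_{n_j}(t_{j+1})\le(3-2^{-j})S.
\]
The lemma follows by letting $j$ tend to infinity.
\end{proof}

By (H3), the functions $f_n(\beta):=\phi_\beta[|\cC_0|\ge n]$ satisfy \eqref{eq:hyp} on $[0,\bcf)$ with $\kappa=1/(6L)$. For them,
\[
\Sigma_n=1+\phi_\beta[|\cC_0|\wedge n]\qquad\text{and}\qquad\Sigma_\infty=1+\chi.
\]
For the rest of this section, $A:=66L$.

The second lemma says that two vertices lying in large clusters are usually in the same one, provided that they have a fair chance of being connected locally. It relies on the cluster-counting idea of Aizenman, Kesten and Newman \cite{AKN}, developed further by Cerf \cite{Cerf}. The closest statement for the random-cluster model is \cite[Lemma 3.1]{WY}, which involves connection probabilities in a box with free boundary conditions. We average over $\beta$ instead, which lets us work with the infinite-volume measure throughout.

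For a finite set $\Lambda\subset\bbV$, let $E(\Lambda)$ be the set of edges with both endpoints in $\Lambda$. Write $\{0\lr y\text{ in }\Lambda\}$ for the event that $0$ and $y$ are joined by an open path in $E(\Lambda)$.

\begin{lemma}\label{lem:two}
Let $q\ge1$ be real and let the lattice be unimodular. Assume that $\chi(\beta)\ge X\ge8$, that $0<\delta\le\frac1{12}$, and that $\beta+(A+1)\delta<\bcf$. Then there exists $t\in[\beta,\beta+(A+1)\delta]$ such that:
\begin{itemize}
\item[{\rm(i)}] $\phi_t[|\cC_0|\ge m]\ge\delta/8$ for every $m\le X/32$;
\item[{\rm(ii)}] for every finite connected $\Lambda\ni0$ and every $y\in\Lambda$,
\[
\tau_t(0,y)\ge\frac{\delta^2}{16}-\frac{8\Delta L\,|\Lambda|}{X\,\phi_t[0\lr y\text{ in }\Lambda]}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Set $n:=\lfloor X/(3\delta)\rfloor$, so that $X/4\le\delta n\le X/3$. Set also
\[
\psi(s):=1-e^{-s/n}\qquad\text{and}\qquad I:=[\beta+A\delta,\beta+(A+1)\delta].
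\]
Since $\Sigma_\infty(\beta)>X\ge3\delta n$, Lemma~\ref{lem:finite} implies that $\Sigma_n(\beta+A\delta)>\delta n$. As $\delta n\ge2$ and $\psi(s)\ge(s\wedge n)/(2n)$, we get
\begin{equation}\label{eq:density}
\phi_t[\psi(|\cC_0|)]\ge\delta/4\qquad\text{for every }t\in I.
\end{equation}
Since $\psi(|\cC_0|)\le\one_{|\cC_0|\ge m}+m/n$, item (i) holds for every $t\in I$.

We now choose $t$. The variable $w_v:=\psi(|\cC_v|)/|\cC_v|$ is decreasing in $\omega$ and takes values in $[0,1/n]$. Integrating (H2) over $I$ with $F=-w_0$, we find $t\in I$ such that
\[
\sum_{e\in\bbE}\Cov_t(-w_0,\omega_e)\le\frac{2L}{\delta n}\le\frac{8L}X.
\]
All these covariances are nonnegative by the FKG inequality. Apply the mass-transport principle to $(x,v)\mapsto\sum_{e\ni x}\Cov_t(-w_v,\omega_e)$. Each edge has two endpoints, so we obtain
\begin{equation}\label{eq:edge}
\sum_{v\in\bbV}\Cov_t(-w_v,\omega_e)\le\frac{16L}X\qquad\text{for every }e\in\bbE.
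\end{equation}

Fix $\Lambda$ and $y$, and let $B:=\{0\lr y\text{ in }\Lambda\}$. We bound $\Cov_t(-w_v,\one_B)$ from both sides. First, $\sum_{e\in E(\Lambda)}\omega_e-\one_B$ is increasing, so the FKG inequality gives
\[
\Cov_t(-w_v,\one_B)\le\sum_{e\in E(\Lambda)}\Cov_t(-w_v,\omega_e).
\]
Second, let $\tilde w_v$ be the value of $w_v$ after an extra open edge is added between $0$ and $y$. Then $\tilde w_v$ is decreasing in $\omega$, satisfies $\tilde w_v\le w_v$, and equals $w_v$ on $B$. Using the FKG inequality again, $\phi_t[w_v\one_B]=\phi_t[\tilde w_v\one_B]\le\phi_t[\tilde w_v]\phi_t[B]$. In other words,
\[
\Cov_t(-w_v,\one_B)\ge\phi_t[B]\,\phi_t[w_v-\tilde w_v].
\]
All clusters are finite, and $\psi(s)+\psi(s')-\psi(s+s')=\psi(s)\psi(s')$. Hence
\[
\sum_{v\in\bbV}(w_v-\tilde w_v)=\psi(|\cC_0|)\,\psi(|\cC_y|)\,\one_{0\not\lr y}.
\]
Sum the two bounds over $v$, and use \eqref{eq:edge} and $|E(\Lambda)|\le\Delta|\Lambda|/2$. This gives
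\[
\phi_t[B]\;\phi_t\big[\psi(|\cC_0|)\psi(|\cC_y|)\one_{0\not\lr y}\big]\le\frac{8\Delta L|\Lambda|}X.
\]
On the other hand, $\phi_t[\psi(|\cC_0|)\psi(|\cC_y|)]\ge\delta^2/16$ by the FKG inequality and \eqref{eq:density}. Since $\psi\le1$, item (ii) follows.
\end{proof}

The third lemma is the only place where Theorem~\ref{thm:gradient} is used. For $h:\bbV\to\mathbb R$, write $\|\nabla h\|_p^p:=\sum_{xy\in\bbE}|h(x)-h(y)|^p$. Set $h_\beta:=\tau_\beta(0,\cdot)$.

\begin{lemma}\label{lem:ode}
Let $q\ge2$ be an integer. For almost every $\beta\in(0,\bcf)$,
\[
(\log\chi)'(\beta)\ge c\,\|\nabla h_\beta\|_2^2.
\]
If $q$ is even, then also $(\log\chi)'(\beta)\ge c\,\|\nabla h_\beta\|_1$.
\end{lemma}

\begin{proof}
Let $W_t(b;xy):=\tau_t(0,x)\tau_t(b,y)-\tau_t(0,y)\tau_t(b,x)$. Apply \eqref{eq:quadratic} to $\phi^{\rm f}_{\Lambda_k,t,q}$ with $a=0$, sum over edges, and integrate in $t$. The free two-point functions converge to $\tau_t$ as $k\to\infty$. So Fatou's lemma gives, for $\beta<\beta'<\bcf$,
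\[
\tau_{\beta'}(0,b)-\tau_\beta(0,b)\ge\frac{\min_eJ_e}{2q}\int_\beta^{\beta'}\sum_{xy\in\bbE}\frac{W_t(b;xy)^2}{\tau_t(b,x)+\tau_t(b,y)}\,dt.
\]
By transitivity, $\sum_b\tau_t(b,x)=\chi(t)$ for every $x$. Consequently,
\[
\sum_bW_t(b;xy)=\chi(t)\big(h_t(x)-h_t(y)\big),
\]
and the Cauchy--Schwarz inequality yields
\[
\sum_b\frac{W_t(b;xy)^2}{\tau_t(b,x)+\tau_t(b,y)}\ge\frac{\chi(t)}2\big(h_t(x)-h_t(y)\big)^2.
\]
Thus $\chi(\beta')-\chi(\beta)\ge c\int_\beta^{\beta'}\chi(t)\|\nabla h_t\|_2^2\,dt$. The first claim follows from Lebesgue's differentiation theorem. The second is proved in the same way, from \eqref{eq:linear} and the triangle inequality.
\end{proof}

We also need some standard geometry; see \cite[Sections 4 and 5]{Woe} and \cite[Chapters 6 and 10]{LP}. By the theorems of Gromov and Trofimov, a transitive graph has either polynomial growth of some integer degree, or growth faster than every polynomial. If $\bbG$ is transient, then $|\Lambda_n|\ge cn^3$. In all cases $|\Lambda_n|\ge cn^2$, since $\beta_c=\infty$ for graphs of linear growth.

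The isoperimetric inequality of Coulhon and Saloff-Coste turns these growth bounds into Sobolev inequalities. For every summable $h\ge0$,
\begin{equation}\label{eq:sobolev}
\|\nabla h\|_1\ge c\|h\|_2,
\qquad\text{and}\qquad
\|\nabla h\|_2\ge c\|h\|_6\quad\text{if $\bbG$ is transient}.
\end{equation}
If $\bbG$ is nonamenable, then $\|\nabla h\|_1\ge c\|h\|_1$.

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
We first prove the bound on $\chi$. Since $\bcf<\infty$ and $\chi$ is nondecreasing, it suffices to treat those $\beta\ge\bcf/2$ for which $\chi(\beta)$ is large.

\smallskip\noindent\textbf{Case (b), $\bbG$ nonamenable.}
Lemma~\ref{lem:ode} gives $(\log\chi)'\ge c\|h_\beta\|_1=c\chi$. That is, $(-1/\chi)'\ge c$ almost everywhere. Integrating from $\beta$ to $\bcf$ gives $1/\chi(\beta)\ge c(\bcf-\beta)$.

\smallskip\noindent\textbf{Case (a), and case (b) with $\bbG$ amenable.}
In both cases, the lattice is unimodular. We claim that there are constants $H$ and $X_0$ such that for every $X\ge X_0$, with $\delta:=HX^{-1/\gamma}$,
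\begin{equation}\label{eq:doubling}
\chi(\beta)\ge X\ \text{ and }\ \beta+(A+2)\delta<\bcf
\quad\Longrightarrow\quad
\chi\big(\beta+(A+2)\delta\big)\ge2X.
\end{equation}
The constant $H\ge1$ is fixed below, and $X_0$ is then taken large enough.

Let $t$ be given by Lemma~\ref{lem:two}, and set
\[
m:=\big\lfloor c_0(\delta^3X)^{1/2}\big\rfloor,
\qquad
c_0:=\min\big\{\tfrac1{32},(2048\Delta^2L)^{-1/2}\big\}.
\]
For $X_0$ large, we have $\frac12c_0(\delta^3X)^{1/2}\le m\le X/32$.

We construct connected sets $\{0\}=U_1\subset U_2\subset\dots\subset U_m$ with $|U_j|=j$. Suppose that $U_j$ has been constructed, with $j<m$. If $|\cC_0|\ge m$, then an open path from $0$ leaves $U_j$. So $0\lr y$ in $U_j\cup\{y\}$ for one of the at most $\Delta m$ vertices $y\notin U_j$ adjacent to $U_j$. By Lemma~\ref{lem:two}(i), this event has probability at least $\delta/(8\Delta m)$ for some such $y$. Set $U_{j+1}:=U_j\cup\{y\}$.

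In this way, $\phi_t[0\lr y\text{ in }U_m]\ge\delta/(8\Delta m)$ for every $y\in U_m$. Lemma~\ref{lem:two}(ii) and the choice of $m$ give
\[
h_t(y)\ge\frac{\delta^2}{16}-\frac{64\Delta^2Lm^2}{\delta X}\ge\frac{\delta^2}{32}
\qquad\text{for every }y\in U_m.
\]
By monotonicity, the same lower bound holds for $h_s$ with $s\in[t,t+\delta]$. We now integrate Lemma~\ref{lem:ode} over this interval, using \eqref{eq:sobolev}. In case (a), where $\gamma=33$,
\[
\log\frac{\chi(t+\delta)}{\chi(t)}\ge c\,\delta\cdot\delta^4m^{1/3}\ge c\,\delta^{11/2}X^{1/6}=cH^{11/2}.
\]
In case (b), where $\gamma=15$,
\[
\log\frac{\chi(t+\delta)}{\chi(t)}\ge c\,\delta\cdot\delta^2m^{1/2}\ge c\,\delta^{15/4}X^{1/4}=cH^{15/4}.
\]
The constants $c$ do not depend on $H$, so we may choose $H$ such that the right-hand side exceeds $\log2$. This proves \eqref{eq:doubling}.

Now let $X:=\chi(\beta)\ge X_0$ and
\[
\bar\beta:=\beta+(A+2)H\sum_{j\ge0}(2^jX)^{-1/\gamma}.
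\]
If $\bar\beta<\bcf$, then iterating \eqref{eq:doubling} gives $\chi(\bar\beta)=\infty$, contradicting (H1). Therefore $\bcf-\beta\le C\chi(\beta)^{-1/\gamma}$.

\smallskip\noindent\textbf{Case (c).}
By submultiplicativity of the growth, there is $\mu>1$ with $|\Lambda_r|\ge\mu^r$ for every $r$. There is also $\rho\in(0,1)$ such that, at any parameter above $\bcf/2$, each edge is open with conditional probability at least $\rho$. Set
\[
X:=\chi(\beta),\qquad
\frac1\gamma:=\frac15\min\Big\{1,\frac{\log\mu}{\log(1/\rho)}\Big\},\qquad
\delta:=X^{-1/\gamma},\qquad
r:=\Big\lfloor\frac{\log X}{2\log(1/\rho)}\Big\rfloor.
\]
Suppose that $X$ is large and that $\beta+(A+1)\delta<\bcf$. Let $t$ be given by Lemma~\ref{lem:two}. For $y\in\Lambda_r$, apply item (ii) to a geodesic from $0$ to $y$, which is open with probability at least $\rho^r\ge X^{-1/2}$. We obtain
\[
\tau_t(0,y)\ge\frac{\delta^2}{16}-\frac{8\Delta L(r+1)}{X^{1/2}}\ge\frac{\delta^2}{32}.
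\]
By the FKG inequality and transitivity, $\tau_t(0,y)\ge(\delta^2/32)^k$ for every $y\in\Lambda_{kr}$. So $\chi(t)\ge(\delta^2\mu^r/32)^k$ for every $k$. But $\delta^2\mu^r\ge\mu^{-1}X^{1/(2\gamma)}>32$, so that $\chi(t)=\infty$. This contradicts (H1), and therefore $\bcf-\beta\le(A+1)\chi(\beta)^{-1/\gamma}$.

\smallskip\noindent\textbf{The tail of the volume.}
This last step is as in \cite[Theorem 1.8]{Hut}. Let $\varepsilon:=\bcf-\beta$ and $S:=1+\chi(\beta+\varepsilon/2)\le C\varepsilon^{-\gamma}$. For $n\ge4S$, \eqref{eq:hyp} gives
\[
\phi_\beta[|\cC_0|\ge n]\le\exp\Big[-\frac{\kappa\varepsilon n}{2S}\Big].
\]
For $1\le n<4S$, the quantity $\varepsilon^{\gamma+1}n$ is bounded, while $\phi_\beta[|\cC_0|>n]\le\phi_{\bcf}[|\cC_0|>1]<1$. The stated bound follows by taking $c$ small enough.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

It remains to pass from the infinite-volume measure to balls with wired boundary conditions. This step works for every real $q\ge1$ and on every amenable lattice. For $\eta\in(0,1)$, let $R(\eta)\ge1$ be the smallest diameter, for the distance of $\bbG$, of a finite nonempty set $U$ with $|\partial U|\le\eta|U|$.

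\begin{proposition}\label{prop:wired}
Fix a real $q\ge1$ and an amenable weighted lattice. Assume that for some $\gamma\ge0$, one has $\chi(\beta)\le C(\beta_c-\beta)^{-\gamma}$ for every $\beta<\beta_c$. Then there exists $c>0$ such that for every $\beta<\beta_c$ and $n\ge0$, with $\varepsilon:=\beta_c-\beta$,
\[
\phi^{\rm w}_{\Lambda_n,\beta,q}[0\lr\partial\Lambda_n]\le\exp\Big[-\frac{c\,\varepsilon\,n}{R(c\,\varepsilon^{\gamma+3})}\Big].
\]
\end{proposition}

\begin{proof}
Set $\theta_0:=1$ and $\theta_n(\beta):=\phi^{\rm w}_{\Lambda_{2n},\beta,q}[0\lr\partial\Lambda_n]$ for $n\ge1$. This sequence is nonincreasing in $n$. In the proof of their Theorem~1.2, Duminil-Copin, Raoufi and Tassion \cite{DRT} show that for some $\kappa>0$,
\[
\theta_n'\ge\kappa\,\frac n{\sum_{k<n}\theta_k}\,\theta_n
\qquad\text{on $(0,\beta_c]$, for every $n\ge1$}.
\]
So Lemma~\ref{lem:finite} applies to $f_n=\theta_n$. We use its notation $\Sigma_n$ and $A$ for this sequence. Set $\delta:=c_1\varepsilon$, where the constant $c_1$ is small enough that $\delta\le\frac1{12}$ and $A\delta\le\varepsilon/4$.

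Our first goal is to find a scale at which $\theta_n\le\delta/2$. Let $\eta\in(0,1)$, to be chosen below, and let $U$ be a set of diameter $R:=R(\eta)$ with $|\partial U|\le\eta|U|$. Let $Z^{\rm w}_t$ and $Z^{\rm f}_t$ be the wired and free partition functions on $U$ at parameter $t$. Then $q^{-|\partial U|}\le Z^{\rm w}_t/Z^{\rm f}_t\le1$, and
\[
\frac d{dt}\log\frac{Z^{\rm w}_t}{Z^{\rm f}_t}=\sum_{e\in E(U)}\frac{J_e}{1-e^{-tJ_e}}\big(\phi^{\rm w}_{U,t,q}[\omega_e]-\phi^{\rm f}_{U,t,q}[\omega_e]\big).
\]
Each term of the sum is nonnegative. Hence there exists $t\in[\beta_c-\varepsilon/2,\beta_c-\varepsilon/4]$ such that
\begin{equation}\label{eq:energy}
\sum_{e\in E(U)}\big(\phi^{\rm w}_{U,t,q}[\omega_e]-\phi^{\rm f}_{U,t,q}[\omega_e]\big)\le\frac{C|\partial U|}\varepsilon.
\end{equation}

For $k\ge1$, let $N$ be the number of vertices of $U$ whose cluster has at least $k$ vertices. Clusters are taken here in $E(U)$, without using the wiring. Opening an edge increases $N$ by at most $2k$, so $2k\sum_e\omega_e-N$ is increasing. By the comparison between boundary conditions, \eqref{eq:energy} and Markov's inequality,
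\[
\phi^{\rm w}_{U,t,q}[N]\le\phi^{\rm f}_{U,t,q}[N]+\frac{Ck|\partial U|}\varepsilon\le\Big(\frac{\chi(t)}k+\frac{Ck\eta}\varepsilon\Big)|U|.
\]
At most $N+k|\partial U|$ vertices are connected to $\partial U$. Moreover, $U$ is contained in the ball of radius $R$ around any $z\in U$. So transitivity and the comparison between boundary conditions give $\theta_R(t)\le\phi^{\rm w}_{U,t,q}[z\lr\partial U]$. Averaging over $z\in U$, we get
\[
\theta_R(\beta_c-\varepsilon/2)\le\theta_R(t)\le\frac{C\varepsilon^{-\gamma}}k+\frac{Ck\eta}\varepsilon.
\]
Choose $k$ of order $\varepsilon^{-\gamma-1}$ so that the first term is at most $\delta/4$. Then choose $\eta:=c\,\varepsilon^{\gamma+3}$, with $c$ so small that the second term is at most $\delta/4$. This gives $\theta_R(\beta_c-\varepsilon/2)\le\delta/2$.

Now take $\ell:=\lceil2R/\delta\rceil\le3R/\delta$. We have
\[
\Sigma_\ell(\beta_c-\varepsilon/2)\le R+\delta\ell/2\le\delta\ell.
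\]
Lemma~\ref{lem:finite} implies that $\Sigma_\infty(\beta+\varepsilon/4)\le3\delta\ell\le9R$. By \eqref{eq:hyp},
\[
\theta_n(\beta)\le\exp\Big[-\frac{\kappa\varepsilon n}{36R}\Big]\qquad\text{for every }n\ge36R.
\]
Since $\phi^{\rm w}_{\Lambda_n,\beta,q}[0\lr\partial\Lambda_n]\le\theta_{\lfloor n/2\rfloor}(\beta)$, the proposition follows for $n\ge72R$. For $1\le n<72R$, the quantity $\varepsilon n/R$ is bounded, and the origin is isolated with probability bounded away from zero. The bound then holds after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A lattice of polynomial growth is amenable, hence unimodular, and it is transient if $D\ge3$. Since $\beta_c\le\bcf$, Theorem~\ref{thm:chi} shows that Proposition~\ref{prop:wired} applies. We may take $\gamma=33$ if $D\ge3$, and $\gamma=15$ if $q$ is even.

For every $n\ge1$, the pigeonhole principle provides $r\in[n,2n]$ such that
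\[
|\partial\Lambda_r|\le\frac{|\Lambda_{2n}|}n\le\frac Cn|\Lambda_r|.
\]
Hence $R(\eta)\le C/\eta$. The rate in Proposition~\ref{prop:wired} is therefore at least $c(\beta_c-\beta)^{\gamma+4}$.
\end{proof}

\begin{remark}\label{rem:plane}
For the nearest-neighbour model on $\bbZ^2$, the hypothesis of Proposition~\ref{prop:wired} is known for every real $q\ge1$. For $q\le4$, it follows from polynomial decay at criticality \cite{DST} and \cite[Theorem 1.7]{Hut}. For $q>4$, it holds with $\gamma=0$, because the critical free measure has exponential decay \cite{DGHMT}. The rate $c_\beta$ is thus bounded below by a power of $\beta_c-\beta$ on the square lattice as well.
\end{remark}

\end{document}
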